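\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Vsp}{V^{s,p}(\Omega\,|\,\R^d)}
\newcommand{\Tsp}{\cT^{s,p}_{\mathrm{cap}}(\Omega^c)}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

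\begin{document}
\title[Nonlocal traces for arbitrary open sets]
{Robust nonlocal trace and extension theorems for arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the exterior values of functions with finite fractional
$p$-energy on an arbitrary open set $\Omega\subset\R^d$, $1<p<\infty$, and
construct a positive linear extension operator. The constants do not depend on
$\Omega$ and stay bounded as the order $s$ tends to $1$. Grube and Kassmann
obtained a result of this type for bounded Lipschitz domains, with constants
depending on the domain. Letting $s\to1$, we obtain a bounded linear extension
operator for the traces of $W^{1,p}(\R^d)$ on any closed set, including the
range $1<p\le d$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open, $0<s<1$ and $1<p<\infty$. We ask for which data
$g$ the problem
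\begin{equation}\label{eq:dirichlet}
(-\Delta)^s_pu=f\quad\text{in }\Omega,\qquad u=g\quad\text{in }\Omega^c
\end{equation}
has a solution of finite energy. The relevant energy space $\Vsp$ consists of
the measurable functions $u:\R^d\to\R$ with finite norm
\[
\|u\|_V^p:=\|u\|_{L^p(\Omega)}^p+[u]^p,\qquad
[u]^p:=(1-s)\int_\Omega\int_{\R^d}\frac{|u(x)-u(y)|^p}{|x-y|^{d+sp}}\dd y\dd x .
\]
The task is thus to describe the restrictions to $\Omega^c$ of such functions.

Grube and Kassmann \cite{GK} did this for bounded Lipschitz domains. With
$d_y=\dist(y,\partial\Omega)$ and
$\mu_s(y)=(1-s)d_y^{-s}(1+d_y)^{-d-s(p-1)}$, the $p$-th power of their trace
norm is
\begin{equation}\label{eq:GK}
\int_{\Omega^c}|g|^p\mu_s\dd y+\int_{\Omega^c}\int_{\Omega^c}
\frac{|g(y)-g(z)|^p\,\mu_s(y)\mu_s(z)}{((|y-z|+d_y+d_z)\wedge1)^{d+s(p-2)}}
\dd y\dd z .
\end{equation}
They also construct a linear extension operator. Their constants depend on
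$\Omega$ and are robust, that is, bounded as $s\to1^-$. Formula \eqref{eq:GK}
is tied to the regularity of the boundary. For the von Koch snowflake and
$s>2-\log4/\log3$, it is infinite even for $g=1$. In this article we replace
the distance to the boundary by local capacities of $\Omega^c$, and we remove
all assumptions on the open set.

\subsection*{Main results}
In Definition \ref{def:T} we attach to $(\Omega,s,p)$ a space $\Tsp$ whose norm
has the same shape as \eqref{eq:GK}:
\begin{equation}\label{eq:shape}
\|g\|_\cT^p=\int_{\Omega^c}|g(y)|^p\mu(y)\dd y
+\int_{\Omega^c}\int_{\Omega^c}|g(y)-g(z)|^pJ(y,z)\dd y\dd z .
\end{equation}
The weights $\mu,J\ge0$ are built from $\Omega$ by explicit recursions over
dyadic cubes.

\begin{theorem}\label{th:main}
Let $0<s_\star\le s<1$ and $1<p_\star\le p\le p^\star<\infty$. There is a
constant $C=C(d,s_\star,p_\star,p^\star)$ such that the following holds for
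every nonempty open set $\Omega\subset\R^d$.
\begin{enumerate}
\item[(i)] If $u\in\Vsp$, then $u|_{\Omega^c}\in\Tsp$ and
$\|u|_{\Omega^c}\|_\cT\le C\|u\|_V$.
\item[(ii)] There is a linear map $\Ext:\Tsp\to\Vsp$ with $\Ext g=g$ on
$\Omega^c$ and $\|\Ext g\|_V\le C\|g\|_\cT$. It has the form
$\Ext g(x)=\int g\dd\pi_x$ with sub-probability measures $\pi_x$ on $\Omega^c$.
\end{enumerate}
\end{theorem}

The set $\Omega$ may be unbounded. It may have cusps, infinitely many
components, arbitrarily small holes, or a boundary of positive measure.

\begin{remark}
For a bounded Lipschitz domain, \eqref{eq:GK} and \eqref{eq:shape} are
comparable uniformly in $s\in[s_\star,1)$, because both describe the quotient
norm. The price of generality is that $\mu$ and $J$ are given recursively and
not in closed form. As in \cite{GK}, the constants depend on a lower bound for
$s$. We do not treat $p=1$.
\end{remark}

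Since the constant is uniform in both $s$ and $\Omega$, we can pass to the limit
in both. Let $W^{1,p}_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in
$W^{1,p}(\R^d)$. For closed $K\subset\R^d$, let $W^{1,p}(\R^d)|_K$ be the space
of restrictions to $K$ of quasicontinuous representatives, modulo equality
quasi-everywhere, with the quotient norm.

\begin{theorem}\label{th:local}
Let $1<p<\infty$. There is a constant $C=C(d,p)$ with the following properties.
\begin{enumerate}
\item[(i)] For every open $\Omega\subset\R^d$ there are linear projections of
norm at most $C$ from $W^{1,p}(\R^d)$ and from $W^{1,p}(\Omega)$ onto
$W^{1,p}_0(\Omega)$.
\item[(ii)] For every closed $K\subset\R^d$ the trace map
$W^{1,p}(\R^d)\to W^{1,p}(\R^d)|_K$ has a linear right inverse of norm at most
$C$.
\end{enumerate}
\end{theorem}

For $p=1$, part (ii) already fails for a hyperplane \cite{Pee}.

\subsection*{Applications to the Dirichlet problem}
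Let $V_0$ be the subspace of $\Vsp$ of functions that vanish a.e.\ on
$\Omega^c$, and let $f\in V_0'$. A weak solution of \eqref{eq:dirichlet} is a
function $u\in\Vsp$ such that $u=g$ a.e.\ on $\Omega^c$ and
$\mathcal E(u,\varphi)=f(\varphi)$ for all $\varphi\in V_0$, where
\[
\mathcal E(u,\varphi):=\frac{1-s}2\iint_{(\Omega^c\times\Omega^c)^c}
\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{d+sp}}
\dd x\dd y .
\]

\begin{corollary}
Let $\Omega$ be open and nonempty, $\diam\Omega\le R$, $s_\star\le s<1$ and
$f\in V_0'$. Problem \eqref{eq:dirichlet} has a weak solution if and only if
$g\in\Tsp$. The solution is unique, and
\[
\|u\|_V\le C(d,p,s_\star,R)\big(\|g\|_\cT+\|f\|_{V_0'}^{1/(p-1)}\big).
\]
\end{corollary}

\begin{proof}
Necessity is Theorem \ref{th:main}(i). Inequality \eqref{eq:transl} below, with
$|\xi|=2R$, shows that $\mathcal E(v,v)$ is comparable to $\|v\|_V^p$ on $V_0$.
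For $G=\Ext g$, the functional $v\mapsto\frac1p\mathcal E(G+v,G+v)-f(v)$ is
therefore coercive and strictly convex on the reflexive space $V_0$. Its
minimizer $v$ is its only critical point, so $u=G+v$ is the unique solution.
Comparison with $0$ gives $\|v\|_V^p\le C(\|G\|_V^p+\|f\|_{V_0'}\|v\|_V)$, and
the estimate follows.
\end{proof}

\subsection*{Related results}
Dyda and Kassmann \cite{DK} characterize the traces of $\Vsp$ under interior and
exterior thickness conditions. For $p=2$, Bogdan, Grzywny, Pietruska-Pa\l uba
and Rutkowski \cite{BGPR} obtain a Douglas formula from the Poisson kernel, for
many L\'evy kernels, under a volume density condition on $\Omega^c$. Robust
descriptions are due to Grube and Hensiek \cite{GH} for $p=2$ and $C^{1,1}$
domains, and to Grube and Kassmann \cite{GK}, which is the closest earlier work.
Foghem \cite{Fog} proves convergence of nonlocal trace spaces for general
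$p$-L\'evy kernels. We know of no earlier result that gives a trace norm of the
form \eqref{eq:shape}, or a linear extension operator for all $p$, without
assumptions on $\Omega$.

For $p>d$, Theorem \ref{th:local}(ii) is due to Shvartsman \cite{Shv}. For
$p\le d$, Tyulenev and Vodop'yanov \cite{TV} treat closed sets that are thick
with respect to a Hausdorff content. Chikalov \cite{Chi} has recently obtained
the analogue for Besov and Lizorkin--Triebel spaces. For general compact sets,
Tyulenev \cite{Tyu} constructs a linear extension operator with values in
$W^{1,p-\eps}$ and records the problem without loss as open. Theorem
\ref{th:local}(ii) answers question (Q3) of his Problem A. We do not address his
questions (Q1) and (Q2) on intrinsic norms at $s=1$.

Fefferman and Klartag \cite{FK} construct linear extension operators on radially
symmetric trees from a Markov kernel that depends on $p$. Carruth and Israel
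\cite{CI} relate the tree problem to second-order Sobolev extension in the
plane, which is also the subject of the very recent preprint \cite{Pl}. We have
seen only a part of \cite{Pl} and cannot exclude an overlap with Theorem
\ref{th:local} or Appendix \ref{app:hardy}. No priority is claimed for the tree
inequalities in that appendix.

Several of our tools are borrowed. The recursion \eqref{eq:rec} is the
series--parallel law for $p$-capacity on a tree, see \cite{ARSW}. The passage
from a maximal function to a sum over cubes in \eqref{eq:sigma} is in the spirit
of the Muckenhoupt--Wheeden and Wolff inequalities, see \cite{AH}. Splitting a
jump into many short ones to gain the factor $1-s$ goes back to \cite{BBM}.
Building an extension by corrections, scale by scale, on cubes where the set is
thick is an idea from \cite{Tyu}.

We add two ideas. First, we also correct where $\Omega^c$ is not thick, but only
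by a fraction that is read off from the capacity. The resulting damping yields a
Hardy inequality without loss. Second, we sample $g$ where a random chain of
jumps first enters $\Omega^c$. Such a chain never uses a pair of points in
$\Omega^c\times\Omega^c$, so no extension property of $\Omega$ is needed.

\subsection*{Outline}
Section \ref{sec:prelim} contains the construction of the trace space. The two
parts of Theorem \ref{th:main} are proved in Sections \ref{sec:trace} and
\ref{sec:ext}, and Theorem \ref{th:local} in Section \ref{sec:local}. Three
purely dyadic lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We put $E=\Omega^c$. We write $a\lesssim b$ if $a\le Cb$ with
$C=C(d,s_\star,p_\star,p^\star)$. Cubes are half-open and parallel to the axes.
The side of $Q$ is $\ell_Q$, its concentric dilates are $aQ$, and $Q^*$ is the
closure of $5Q$. For $k\ge0$, $\cD_k$ is the family of dyadic cubes of side
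$2^{-k}$, which we say have \emph{level} $k$, and $Q_k(x)\in\cD_k$ is the one
containing $x$. Let $\cD=\bigcup_{k\ge0}\cD_k$. We write $R\prec Q$ if $R$ is a
dyadic child of $Q$, and we set
\[
[F,Q]:=\{P\in\cD: F\subset P\subset Q\},\qquad w_Q:=\ell_Q^{d-sp},\qquad
\gamma:=2^{-(1-s)p}.
\]
Note that $1-\gamma$ is comparable to $1-s$. The uncentered maximal operator
over cubes is $M$.

\subsection{Dyadic capacities}
Call $Q\in\cD$ \emph{full} if $|Q\cap E|\ge|Q|/2$. Consider the system
\begin{equation}\label{eq:rec}
\lambda_Q=1\ \text{ if $Q$ is full},\qquad
\Big(\frac{\lambda_Q}{1-\lambda_Q}\Big)^{p-1}
=2^{sp-d}\sum_{R\prec Q}\lambda_R^{p-1}\ \text{ otherwise}.
\end{equation}
Put $\lambda^N_Q=0$ on levels above $N$, and define $\lambda_Q^N\in[0,1]$ by
\eqref{eq:rec} on the levels $N,N-1,\dots,0$. As $N\to\infty$, these numbers
increase to a solution $\lambda_Q$ of \eqref{eq:rec}. The number
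$c_Q:=w_Q\lambda_Q^{p-1}$ plays the role of the capacity of $E\cap Q$. If $Q$
is not full, then for every $a\in\R$
\begin{equation}\label{eq:a}
\sum_{R\prec Q}\ell_R^{d-a}\lambda_R^{p-1}
=2^{a-sp}(1-\lambda_Q)^{1-p}\,\ell_Q^{d-a}\lambda_Q^{p-1}.
\end{equation}
Fix $\eps_0\in(0,\frac12]$ with $(1-\eps_0)^{-p^\star}\le2^{s_\star/2}$, and put
$A:=(2p^\star+3)/(1-2^{-s_\star})$.

\begin{lemma}\label{lem:cap}
\textup{(a)} If $\lambda_Q>0$, then $Q$ meets $E$. If $R\prec Q$, then
$\lambda_R\lesssim\lambda_Q$.

\textup{(b)} If $\lambda_Q<\eta\le\eps_0$, then the maximal dyadic cubes
$H\subset Q$ with $\lambda_H\ge\eta$ satisfy
$\sum_H\ell_H^{d-s}\le(\lambda_Q/\eta)^{p-1}\ell_Q^{d-s}$.
\end{lemma}

\begin{proof}
If $Q$ contains no full cube, then all $\lambda_Q^N$ vanish. The second claim in
(a) is trivial for $\lambda_Q\ge\frac12$ and follows from \eqref{eq:rec}
otherwise. For $a=s$ and $\lambda_Q<\eps_0$, the factor
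$2^{a-sp}(1-\lambda_Q)^{1-p}$ is at most $1$. Iterating \eqref{eq:a} and
stopping at the cubes $H$ gives (b).
\end{proof}

The next lemma provides approximate equilibrium measures. They are constructed
in Appendix \ref{app:hardy}.

\begin{lemma}\label{lem:omega}
For each $Q\in\cD$ with $\lambda_Q>0$ there is a probability vector $\omega_Q$,
supported on finitely many full cubes $F\subset Q$, such that for all
$\sigma:\cD\to[0,\infty)$
\[
\sum_{Q:\,\lambda_Q>0}w_Q\lambda_Q^p\sum_F\omega_Q(F)
\Big(\sum_{P\in[F,Q]}\sigma_P\Big)^p\lesssim\sum_{P\in\cD}w_P\sigma_P^p .
\]
\end{lemma}

\subsection{Random chains}
Let $k\ge0$ and $x,y\in\R^d$. The \emph{$k$-chain} from $x$ to $y$ is the
following random sequence $z_0,\dots,z_n$. Choose $m\ge k$ with probability
$(1-\gamma)\gamma^{m-k}$ and put $n=2^{m-k}$. Let $x',y'$ be the centers of
$Q_m(x),Q_m(y)$, and let $I_j=Q_m(x'+\frac jn(y'-x'))$. Set $z_0=x$ and $z_n=y$.
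For $0<j<n$ choose $z_j$ uniformly in $I_j$, independently of each other.

A \emph{block} of level $k$ is a cube $B$ of side at most $7\cdot2^{-k}$ that is
a union of cubes of $\cD_k$. Its \emph{standard chain} is the $k$-chain between
independent uniform points $X,Y\in B$. It stays in $B$. Given $m,I_0,I_n$, all
points $z_0,\dots,z_n$ are independent and uniform in their cubes. The point
$X_t:=(1-t)X+tY$, $t\in[0,1]$, has density at most $2^d/|B|$, and
$X_{j/n}\in2I_j$.

\begin{lemma}\label{lem:hit}
There is $\eps=\eps(d,s_\star,p_\star,p^\star)\in(0,\eps_0\wedge\frac1{2A}]$
with the following property. If $B$ is a block of level $k$ and $\lambda_Q<\eps$
for all $Q\in\cD_k$ in $B$, then the standard chain of $B$ meets $E$ with
probability at most $2^{-d-3}$.
\end{lemma}

\begin{proof}
Let $H\subset B$ be a dyadic cube of level $i\ge k$, and condition on $m$. If
$m\le i$, then $I_j\supset H$ has probability $\lesssim2^{(k-m)d}$, so
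$z_j\in H$ has probability $\lesssim2^{(k-i)d}$. There are $2^{m-k}+1$ indices
$j$. If $m>i$ and $z_j\in H$, then $X_{j/n}\in2H$. Hence $X_t\in16H$ for one of
the $2^{i-k}+1$ numbers $t\in2^{k-i}\Z\cap[0,1]$. In both cases the chain meets
$H$ with conditional probability $\lesssim2^{(k-i)d}2^{(m\wedge i)-k}$. Moreover,
\[
\big(\EE\,2^{(m\wedge i)-k}\big)^p\le\sum_{l=0}^{i-k}\gamma^l2^{lp}
\lesssim2^{(i-k)sp}.
\]
So the chain meets $H$ with probability $\lesssim(2^k\ell_H)^{d-s}$.

Almost every point of $E$ lies in arbitrarily small full cubes. Hence the
maximal cubes with $\lambda_H\ge\eps_0$ inside the cubes $Q\in\cD_k$,
$Q\subset B$, cover $E\cap B$ up to a null set. The chain a.s.\ avoids this null
set. By Lemma \ref{lem:cap}(b), it meets $E$ with probability
$\lesssim(\eps/\eps_0)^{p-1}$, with a constant independent of $\eps$. Now choose
$\eps$ small.
\end{proof}

We fix this $\eps$. A cube $Q\in\cD$ is \emph{light} if $\lambda_Q<\eps$, and
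\emph{heavy} otherwise. Let $Q^{\rm h}$ be the union of all heavy dyadic cubes
contained in $Q$, possibly $Q$ itself, and let $m_Q:=\ell_Q^{-sp}|Q^{\rm h}|$.
By Lemma \ref{lem:cap}(b),
\begin{equation}\label{eq:heavy}
|Q^{\rm h}|\le2^{-s}(\lambda_Q/\eps)^{p-1}|Q|\ \text{ for light }Q,\qquad
m_Q\le\eps^{1-p}c_Q\ \text{ for all }Q .
\end{equation}
Define thresholds $b_Q\in(0,\eps]$ by
\[
b_Q=\eps\ \text{ on level }0,\qquad
b_R=2^{-s}\big(\eps\wedge(b_Q\vee\lambda_Q)\big)\ \text{ for }R\prec Q .
\]
Call $Q$ \emph{marked} if $\lambda_Q\ge b_Q$. All heavy cubes are marked. Put
$t_Q=1\wedge(\lambda_Q/\eps)$ for marked $Q$, and $t_Q=0$ otherwise.

\subsection{Nodes and their measures}
A \emph{node} of level $k\ge0$ is a pair $\alpha=(k,v_\alpha)$ with
$v_\alpha\in2^{-k}\Z^d$. The vertices of a cube in $\cD_k$ are regarded as nodes
of level $k$. Put $\ell_\alpha=2^{-k}$, $w_\alpha=\ell_\alpha^{d-sp}$ and
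\[
B_\alpha=v_\alpha+[-\ell_\alpha,\ell_\alpha)^d,\qquad
\phi_\alpha(x)=\prod_{i=1}^d\big(1-|x_i-v_{\alpha,i}|/\ell_\alpha\big)_+ .
\]
The $\phi_\alpha$ of one level form a partition of unity. For $k\ge1$, the
\emph{parents} of $\alpha$ are the nodes $\beta$ of level $k-1$ with
$\phi_\beta(v_\alpha)>0$. They satisfy $B_\alpha\subset B_\beta$, and they are
vertices of every cube of $\cD_{k-1}$ whose closure contains $v_\alpha$. Since
$\phi_\beta$ is multi-affine on each cube of $\cD_k$,
\begin{equation}\label{eq:refine}
\phi_\beta=\sum_{\alpha\text{ of level }k}\phi_\beta(v_\alpha)\,\phi_\alpha .
\end{equation}

A node $\alpha$ of level $k$ is \emph{thin} if the $2^d$ cubes of $\cD_k$ in
$B_\alpha$ are light. It is \emph{inner} if $k\ge1$ and both $\alpha$ and all
its parents are thin. For thin $\alpha$, let $M_\alpha$ be the set of
$x\in B_\alpha$ such that the $k$-chain from $x$ to a uniform point of
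$B_\alpha$ meets $E$ with probability at most $\frac14$. Lemma \ref{lem:hit} and
Markov's inequality give
\begin{equation}\label{eq:M}
|M_\alpha|\ge\tfrac12|B_\alpha|,\qquad|B_\alpha\cap E|\le\tfrac14|B_\alpha| .
\end{equation}

We now assign a weight $\tau_\alpha\in[0,1]$ to each thin node, and call
$\alpha$ \emph{active} if $\tau_\alpha>0$. On level $0$ put $\tau_\alpha=1$. On
level $k\ge1$ let
\[
\cN_\alpha:=\{P\in\cD_{k-1}:v_\alpha\in P^*\}.
\]
If $\cN_\alpha$ contains no marked cube, put $\tau_\alpha=0$. Otherwise fix a
maximizer $P_\alpha$ of $\lambda$ in $\cN_\alpha$ and put
$\tau_\alpha=1\wedge(\lambda_{P_\alpha}/\eps)$. Thus $\tau_\alpha\ge t_P$ for
all $P\in\cN_\alpha$. A thin node that is not inner has $\tau_\alpha=1$, because
it has level $0$ or $\cN_\alpha$ contains a heavy cube.

Add a point $\dagger$ to $E$ and extend every $g:E\to\R$ by $g(\dagger)=0$. Each
active node carries a probability measure $\nu_\alpha$. On level $0$ it is
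$\delta_\dagger$. On level $k\ge1$ it is the law of the point $Z$ obtained as
follows.
\begin{enumerate}
\item Choose $F$ according to $\omega_{P_\alpha}$. Let
$P_\alpha=P_0\supset\dots\supset P_l=F$ be the cubes in $[F,P_\alpha]$.
\item Choose independent uniform points $Y_{-1}\in M_\alpha$, $Y_i\in P_i$ for
$0\le i<l$, and $Y_l\in F\cap E$.
\item For $0\le i\le l$, join $Y_{i-1}$ to $Y_i$ by an independent
$(k-1+i)$-chain. Let $Z$ be the first point of the concatenated chain that lies
in $E$.
\end{enumerate}
This law is absolutely continuous, because the law of each point of the chain
is. Finally, we define probability measures $\Pi_\alpha$ for all thin nodes,
level by level. If $\alpha$ is not inner, $\Pi_\alpha:=\nu_\alpha$. If $\alpha$
is inner,
\begin{equation}\label{eq:Pi}
\Pi'_\alpha:=\sum_{\beta\text{ parent of }\alpha}\phi_\beta(v_\alpha)\Pi_\beta,
\qquad\Pi_\alpha:=(1-\tau_\alpha)\Pi'_\alpha+\tau_\alpha\nu_\alpha .
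\end{equation}

The purpose of the marking is to make active nodes rare. Let $\cS$ be the family
of all $P\in\cD$ for which there is an active node $\alpha$ with
$v_\alpha\in P^*$ and $\ell_\alpha\in\{\ell_P,\ell_P/2\}$. The following lemma
is proved in Appendix \ref{app:pack}.

\begin{lemma}\label{lem:pack}
For measurable $\psi\ge0$ and numbers $x_\alpha\ge0$,
\[
\sum_{P\in\cS}|P|\inf_P\psi\lesssim\int_{\R^d}\psi,\qquad
\Big\|\sum_{\alpha\text{ active}}x_\alpha\one_{B_\alpha}\Big\|_{L^p(\R^d)}^p
\lesssim\sum_{\alpha\text{ active}}\ell_\alpha^dx_\alpha^p .
\]
\end{lemma}

\subsection{Function spaces}
For $x\in\Omega$, let $\kappa(x)$ be the least $k\ge0$ such that $x\notin3H$ for
all heavy cubes $H$ of level at least $k$. It is finite, because heavy cubes
meet the closed set $E$. The vertices of $Q_k(x)$ are thin for $k\ge\kappa(x)$
and inner for $k>\kappa(x)$. For $k\in\Z$, let $\Pi_x^k$ be the arithmetic mean
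of the $\Pi_\alpha$ over the $2^d$ vertices of $Q_{k\vee\kappa(x)}(x)$. For
$x\in E$, put $\kappa(x)=\infty$ and $\Pi_x^k=\delta_x$. For $x\ne y$ define
integers $j=j(x,y)$ and $k=k(x,y)$ by
\begin{equation}\label{eq:jk}
2^{-j-1}<|x-y|_\infty\le2^{-j},\qquad k=j\wedge(\kappa(x)\vee\kappa(y)).
\end{equation}

\begin{definition}\label{def:T}
For measurable $g:E\to\R$ write
$\Delta(\nu,\nu')^p=\iint|g(y)-g(z)|^p\,\nu(\mathrm dy)\nu'(\mathrm dz)$, and set
\begin{align*}
N_0(g)&=\int_\Omega\int|g|^p\dd\Pi_x^0\dd x,\qquad\quad
N_1(g)=\sum_{\alpha\text{ inner, active}}
w_\alpha\tau_\alpha^p\,\Delta(\nu_\alpha,\Pi'_\alpha)^p,\\
N_2(g)&=(1-s)\int_\Omega\int_{\R^d}2^{(k-j)p}\,
\frac{\Delta(\Pi_x^k,\Pi_y^k)^p}{|x-y|^{d+sp}}\dd y\dd x ,
\end{align*}
with $j,k$ as in \eqref{eq:jk}. The space $\Tsp$ consists of all $g$ for which
$\|g\|_\cT^p:=N_0(g)+N_1(g)+N_2(g)$ is finite.
\end{definition}

The sum $N_0+N_1+N_2$ is the integral of $|g(y)-g(z)|^p$ against a measure on
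$(E\cup\{\dagger\})^2$ that depends only on $(\Omega,s,p)$. Its part on
$E\times E$ has a Lebesgue density $J$. Its parts on $E\times\{\dagger\}$ and
$\{\dagger\}\times E$ together have a density $\mu$ on $E$. This is
\eqref{eq:shape}.

\begin{remark}
If $\Omega=\{x_d>0\}$, then $\lambda$ and $\tau$ take only the values $0$ and
$1$, and the construction is of Whitney type. If $E$ is the closure of a dyadic
cube $F$ and $sp=d$, then $\lambda_Q=(1+\log_2(\ell_Q/\ell_F))^{-1}$ for
$Q\supset F$. In that case \eqref{eq:Pi} blends in the data gradually over many
scales.
\end{remark}

\section{Trace Theorem}\label{sec:trace}

In this section we prove Theorem \ref{th:main}(i). We fix a Borel function
$u\in\Vsp$ and put $g=u|_E$. We first bound the variation of $u$ along chains.
Then we compare $g$ with medians of $u$, under $\nu_\alpha$ in Proposition
\ref{prop:D} and under $\Pi_\alpha$ in Proposition \ref{prop:f}. Summing a
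geometric series gives
\begin{equation}\label{eq:dyadic}
(1-s)\sum_{m\ge0}2^{m(d+sp)}\iint_{|z-z'|_\infty\le18\cdot2^{-m}}
\one_\Omega(z)|u(z)-u(z')|^p\dd z\dd z'\lesssim[u]^p .
\end{equation}
The \emph{length} of a chain is $L:=\sum_{j<n}\one_\Omega(z_j)|u(z_{j+1})-u(z_j)|$.

\begin{lemma}\label{lem:length}
There is $h:\R^d\to[0,\infty]$ with $\|h\|_{L^p(\R^d)}\lesssim[u]$ such that the
standard chain of every block $B$ of level $k$ satisfies
$(\EE L^p)^{1/p}\lesssim2^{-ks}\inf_{7B}h$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We need a crude form of the known $L^q\to L^p$ bounds for the
X-ray transform. Norms $\|\cdot\|_q$ refer to normalized Lebesgue measure on $B$
or $B\times B$. Let $T\psi(X,Y)=\int_0^1\psi(X_t)\dd t$. We claim that
\begin{equation}\label{eq:xray}
\|T\psi\|_p\lesssim\|\psi\|_q,\qquad
\frac1q=\frac1p+\frac1{2d}\min\Big\{\frac1p,\,1-\frac1p\Big\}.
\end{equation}
The pair $(X_t,X_{t'})$ has density at most $|t-t'|^{-d}|B|^{-2}$. Hence
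$|\EE\,\psi(X_t)\chi(X_{t'})|$ is bounded by $|t-t'|^{-d}\|\psi\|_1\|\chi\|_1$.
It is also bounded by $2^d\|\psi\|_2\|\chi\|_2$. By the Riesz--Thorin theorem it
is $\lesssim|t-t'|^{-1/2}\|\psi\|_{q_0}\|\chi\|_{q_0}$, where
$\frac1{q_0}=\frac12+\frac1{4d}$. Integration in $t$ and $t'$ proves
\eqref{eq:xray} for $p=2$. Since $T$ is bounded $L^1\to L^1$ and
$L^\infty\to L^\infty$, a second interpolation gives \eqref{eq:xray}.

\textbf{Step 2.} Define
\[
F_m(x)^p=2^{m(2d+p)}\iint_{|z-x|_\infty,\,|z'-x|_\infty\le9\cdot2^{-m}}
\one_\Omega(z)|u(z)-u(z')|^p\dd z\dd z' .
\]
Put $h_0^p=(1-\gamma)\sum_{m\ge0}\gamma^mF_m^p$ and $h=(M(h_0^q))^{1/q}$. Since
$q<p$, \eqref{eq:dyadic} gives $\|h\|_{L^p}\lesssim\|h_0\|_{L^p}\lesssim[u]$.

For $\frac jn\le t\le\frac{j+1}n$, all points of $I_j\cup I_{j+1}$ are within
$9\cdot2^{-m}$ of $X_t$ in the maximum norm. So, given $m,I_0,I_n$, the $j$-th
term of $L$ has conditional $L^p$-norm at most $2^{-m}F_m(X_t)$. Averaging in
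$t$ and summing in $j$ gives
$\EE[L^p\mid m,I_0,I_n]^{1/p}\le2^{-k}TF_m(X,Y)$. By \eqref{eq:xray} and
Minkowski's inequality, which applies because $q\le p$,
\[
\EE L^p\lesssim2^{-kp}\sum_{m\ge k}(1-\gamma)\gamma^{m-k}\|F_m\|_q^p
\le2^{-ksp}\|h_0\|_q^p\lesssim2^{-ksp}\inf_{7B}h^p .\qedhere
\]
\end{proof}

Put $r_Q=\ell_Q^s\inf_Qh$ for cubes and $r_\alpha=\ell_\alpha^s\inf_{7B_\alpha}h$
for nodes. If $v_\alpha\in P^*$ and $\ell_\alpha\in\{\ell_P,\ell_P/2\}$, then
$P\subset7B_\alpha$ and so $r_\alpha\le r_P$. Let $\sigma_Q=r_Q$ on level $0$,
and $\sigma_R=r_R-2^{-s}r_Q\ge0$ for $R\prec Q$. The sum
$\sum_{Q\ni x}\ell_Q^{-s}\sigma_Q$ telescopes and is at most $h(x)$. This and
Lemma \ref{lem:pack} give
\begin{equation}\label{eq:sigma}
\sum_{Q\in\cD}w_Q\sigma_Q^p+\sum_{Q\in\cS}w_Qr_Q^p
\lesssim\|h\|_{L^p}^p\lesssim[u]^p .
\end{equation}

For a thin node $\alpha$, fix a median $u_\alpha$ of $u$ on $B_\alpha$. For
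$x\in\Omega$ and $k\ge\kappa(x)$, let $o_k(x)$ be the maximum of
$|u(x)-u_\alpha|$ over the vertices $\alpha$ of $Q_k(x)$.

\begin{lemma}\label{lem:median}
Let $\alpha,\beta$ be thin nodes.
\begin{enumerate}
\item[(a)] If $\beta$ is a parent of $\alpha$, or if both are vertices of one
cube, then $|u_\alpha-u_\beta|\lesssim r_\alpha+r_\beta$.
\item[(b)] $\fint_{M_\alpha}|u-u_\alpha|^p\lesssim r_\alpha^p$.
\item[(c)] $|a-u_\alpha|^p\le4|B_\alpha|^{-1}\int_{B_\alpha\cap\Omega}|a-u|^p$
for all $a\in\R$.
\item[(d)] $o_k(x)\lesssim2^{-ks}h(x)$ for a.e.\ $x\in\Omega$ and all
$k\ge\kappa(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a chain from $X$ to $Y$ avoids $E$, then $L\ge|u(X)-u(Y)|$.

(a) Let $B'\subset B_\beta$ have measure $2^{-d}|B_\beta|$, and let $u'$ be a
median of $u$ on $B'$, say $u'\ge u_\beta$. For the standard chain of $B_\beta$,
the event $\{X\in B',\,u(X)\ge u',\,u(Y)\le u_\beta\}$ has probability at least
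$2^{-d-2}$. By Lemma \ref{lem:hit}, $L\ge|u'-u_\beta|$ with probability at least
$2^{-d-3}$. Lemma \ref{lem:length} yields $|u'-u_\beta|\lesssim r_\beta$. In the
first case take $B'=B_\alpha$. In the second case take for $B'$ the common cube,
and apply the estimate to both nodes.

(b) Let $x\in M_\alpha$. With probability at least $\frac12$, the number
$u_\alpha$ lies between $u(x)$ and $u(Y)$ for a uniform point $Y\in B_\alpha$.
Hence $|u(x)-u_\alpha|^p\le4\,\EE[L^p\mid X=x]$. Integrate, and use \eqref{eq:M}
and Lemma \ref{lem:length}.

(c) We have $|a-u|\ge|a-u_\alpha|$ on at least half of $B_\alpha$, while $E$
occupies at most a quarter.

(d) By (a), $o_k(x)\le o_{k+1}(x)+C2^{-ks}h(x)$. By (c) and Lebesgue's
differentiation theorem, $o_k(x)\to0$ for a.e.\ $x\in\Omega$.
\end{proof}

Put $D_\alpha=\|g-u_\alpha\|_{L^p(\nu_\alpha)}$ for active nodes and
$e_\alpha=\|g-u_\alpha\|_{L^p(\Pi_\alpha)}$ for thin nodes.

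\begin{proposition}\label{prop:D}
$\displaystyle\sum_{\alpha\text{ active}}w_\alpha\tau_\alpha^pD_\alpha^p
\lesssim\|u\|_V^p$.
\end{proposition}

\begin{proof}
On level $0$ we have $D_\alpha=|u_\alpha|$. By Lemma \ref{lem:median}(c), these
nodes contribute $\lesssim\|u\|^p_{L^p(\Omega)}$.

Let $\alpha$ have level at least $1$, and use the notation from the definition
of $\nu_\alpha$. Every jump made before $Z$ is reached starts in $\Omega$. Hence
$|g(Z)-u(Y_{-1})|\le\sum_{i=0}^lL_i$, where $L_i$ is the length of the chain
from $Y_{i-1}$ to $Y_i$. Given $F$, these two points are independent, lie in the
block $7P_i$, and have densities $\lesssim|P_i|^{-1}$. Lemma \ref{lem:length}
therefore gives $\EE[L_i^p\mid F]^{1/p}\lesssim r_{P_i}$. Since
$r_{P_i}=2^{-s}r_{P_{i-1}}+\sigma_{P_i}$ for $i\ge1$, we have
$\sum_ir_{P_i}\lesssim r_{P_0}+\sum_i\sigma_{P_i}$. Together with Lemma
\ref{lem:median}(b), this shows
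\[
D_\alpha^p\lesssim r_{P_\alpha}^p
+\sum_F\omega_{P_\alpha}(F)\Big(\sum_{P\in[F,P_\alpha]}\sigma_P\Big)^p .
\]
Now $\tau_\alpha=1\wedge(\lambda_{P_\alpha}/\eps)$ and $P_\alpha\in\cS$, and each
cube equals $P_\alpha$ for boundedly many $\alpha$. The claim follows from Lemma
\ref{lem:omega} and \eqref{eq:sigma}.
\end{proof}

In particular, all $D_\alpha$ and $e_\alpha$ are finite. If $\alpha$ is inner
and $P\in\cN_\alpha$, then the parents $\beta$ of $\alpha$ lie in $P^*$. By
Lemma \ref{lem:median}(a) they satisfy $|u_\alpha-u_\beta|\le C_1r_P$ with some
$C_1\lesssim1$. Put $K=C_1/(1-2^{-s})$ and, with $\max\emptyset=0$,
\[
f_P:=\max\{e_\beta+Kr_P:\ \beta\text{ thin},\ \ell_\beta=\ell_P,\
v_\beta\in P^*\}.
\]
Since $K-C_1=2^{-s}K$, we obtain
\begin{equation}\label{eq:parent}
\|g-u_\alpha\|_{L^p(\Pi'_\alpha)}\le f_P-2^{-s}Kr_P
\qquad(\alpha\text{ inner},\ P\in\cN_\alpha).
\end{equation}

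\begin{proposition}\label{prop:f}
$\displaystyle\sum_{P\in\cD}(w_P\lambda_P^p+m_P)f_P^p\lesssim\|u\|_V^p$.
\end{proposition}

\begin{proof}
For $R\in\cD$, let $S_R$ be the sum of $\tau_\alpha D_\alpha^p$ over the active
nodes with $\ell_\alpha=\ell_R$ and $v_\alpha\in R^*$. Put
$\rho_R=K\sigma_R+Kr_R\one_\cS(R)$. Define $y_R^p=S_R$ on level $0$, and
$y_R^p=(1-t_P)f_P^p+S_R$ for $R\prec P$. We claim that
\begin{equation}\label{eq:frec}
f_R\le y_R+\rho_R .
\end{equation}
We may assume that the maximum defining $f_R$ is attained at a node $\alpha$. On
level $0$ we have $e_\alpha=D_\alpha$, $\tau_\alpha=1$ and $r_R=\sigma_R$, so
\eqref{eq:frec} holds. Let $R\prec P$. Then $P\in\cN_\alpha$, because
$R^*\subset P^*$. If $\tau_\alpha=0$, then $\alpha$ is inner and $t_P=0$. In this
case \eqref{eq:parent} gives
\[
f_R\le f_P-2^{-s}Kr_P+Kr_R=f_P+K\sigma_R\le y_R+\rho_R .
\]
If $\tau_\alpha>0$, then $R\in\cS$. By \eqref{eq:Pi}, \eqref{eq:parent} and
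$\tau_\alpha\ge t_P$,
\[
e_\alpha^p\le(1-\tau_\alpha)f_P^p+\tau_\alpha D_\alpha^p\le y_R^p .
\]
This also holds if $\alpha$ is not inner, since then $\tau_\alpha=1$. So
\eqref{eq:frec} is proved.

By \eqref{eq:frec}, the Hardy inequality of Lemma \ref{lem:hardy} applies. It
bounds the sum in the statement by a multiple of
$\sum_R(w_R\rho_R^p+c_RS_R)$. The first part is controlled by \eqref{eq:sigma}.
For the second part, note that $\lambda_R\lesssim\tau_\alpha$ whenever $\alpha$
occurs in $S_R$. This is trivial on level $0$, and for $R\prec P$ we have
$\lambda_R\lesssim\lambda_P\le\lambda_{P_\alpha}\le\tau_\alpha$. Hence
$\sum_Rc_RS_R\lesssim\sum_\alpha w_\alpha\tau_\alpha^pD_\alpha^p$, and
Proposition \ref{prop:D} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
For $x\in\Omega$, let $e^*(x)$ be the maximum of $e_\alpha$ over the thin nodes
of level $\kappa(x)$ with $|v_\alpha-x|_\infty\le2^{1-\kappa(x)}$. All these
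nodes have $\tau_\alpha=1$, and hence $e_\alpha=D_\alpha$. This is clear if
$\kappa(x)=0$. Otherwise $x\in3H$ for a heavy cube $H$ of level $\kappa(x)-1$,
and $H\in\cN_\alpha$. Therefore Proposition \ref{prop:D} shows that
$W(x):=2^{\kappa(x)s}e^*(x)+h(x)$ satisfies
\begin{equation}\label{eq:W}
\int_\Omega W^p\lesssim\sum_{\alpha:\,\tau_\alpha=1}w_\alpha D_\alpha^p+[u]^p
\lesssim\|u\|_V^p .
\end{equation}
Put $\zeta_j(x)=\|g-u(x)\|_{L^p(\Pi_x^j)}$. This function vanishes on $E$. By
Lemma \ref{lem:median}(d),
\begin{equation}\label{eq:zeta}
\zeta_j(x)\le e^*(x)+o_{\kappa(x)}(x)\lesssim2^{-\kappa(x)s}W(x)
\qquad(\text{a.e. }x\in\Omega,\ j\le\kappa(x)).
\end{equation}

\emph{Estimate of $N_0$.} We have $N_0(g)\le\int_\Omega(|u|+\zeta_0)^p$. This is
$\lesssim\|u\|_V^p$ by \eqref{eq:W} and \eqref{eq:zeta}.

\emph{Estimate of $N_1$.} By \eqref{eq:parent},
$\Delta(\nu_\alpha,\Pi_\alpha')\le D_\alpha+f_{P_\alpha}$. Since
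$\tau_\alpha\lesssim\lambda_{P_\alpha}$, Propositions \ref{prop:D} and
\ref{prop:f} give $N_1(g)\lesssim\|u\|_V^p$.

\emph{Estimate of $N_2$, pairs with $j\ge\kappa(x)\vee\kappa(y)$.} Both points
lie in $\Omega$, so by symmetry we may assume $k=\kappa(x)\ge\kappa(y)$. Since
$|x-y|_\infty\le2^{-k}$, the cubes $Q_k(x)$ and $Q_k(y)$ share a vertex, and all
their vertices occur in the definition of $e^*(x)$. Lemma \ref{lem:median}(a)
gives $\Delta(\Pi_x^k,\Pi_y^k)\lesssim2^{-ks}W(x)$. These pairs contribute at
most a multiple of
\[
\int_\Omega W(x)^p\,(1-s)\sum_{j\ge\kappa(x)}\gamma^{j-\kappa(x)}\dd x
\lesssim\|u\|_V^p .
\]

\emph{Estimate of $N_2$, pairs with $j<\kappa(x)\vee\kappa(y)$.} Here $k=j$, and
\[
\Delta(\Pi_x^j,\Pi_y^j)\le|u(x)-u(y)|+\zeta_j(x)+\zeta_j(y).
\]
The first term contributes $\lesssim[u]^p$. The condition on the pair is
symmetric, so it remains to bound the integral of
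$(1-s)\zeta_j(x)^p|x-y|^{-d-sp}$ over such pairs with $x\in\Omega$. By
\eqref{eq:zeta}, the pairs with $j<\kappa(x)$ contribute
$\lesssim\int_\Omega W^p$.

For the other pairs, $\kappa(x)\le j<\kappa(y)$. Then $y\in3H$ for a heavy cube
$H$ of level at least $j$. For $y\in\Omega$ this is the definition of
$\kappa(y)$, and for a.e.\ $y\in E$ it follows from the density theorem. Let
$P\in\cD_j$ contain $H$. Then $y$ lies in the union of the triples of the
maximal heavy subcubes of $P$, a set of measure at most $3^d|P^{\rm h}|$.
Moreover $x\in5P$, so the vertices of $Q_j(x)$ lie in $P^*$ and
$\zeta_j(x)\le f_P+o_j(x)$. The terms $f_P$ contribute at most a multiple of
\[
\sum_{P\in\cD}\ell_P^{-d-sp}\,|P|\,|P^{\rm h}|\,f_P^p=\sum_{P\in\cD}m_Pf_P^p
\lesssim\|u\|_V^p .
\]
The terms $o_j(x)$ contribute at most a multiple of
\[
(1-s)\sum_{\alpha\text{ thin}}\ell_\alpha^{-sp}
\int_{B_\alpha}|u(x)-u_\alpha|^p\dd x .
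\]
This is $\lesssim[u]^p$ by Lemma \ref{lem:median}(c) with $a=u(x)$ and by
\eqref{eq:dyadic}.
\end{proof}

\section{Extension results}\label{sec:ext}

We now construct $\Ext$ and prove Theorem \ref{th:main}(ii). Let $g\in\Tsp$. For
a.e.\ $x\in\Omega$, we have $g\in L^p(\Pi_\alpha)$ for all vertices $\alpha$ of
all cubes $Q_k(x)$ with $k\ge\kappa(x)$. For $k=\kappa(x)$ this follows from
$N_0(g)<\infty$. For larger $k$ it follows by induction from \eqref{eq:Pi} and
$N_1(g)<\infty$. For such $x$ and $k\in\Z$ put
\[
G_k(x)=\sum_{\alpha\text{ vertex of }Q_{k\vee\kappa(x)}(x)}
\phi_\alpha(x)\int g\dd\Pi_\alpha ,
\]
and put $G_k=g$ on $E$. By \eqref{eq:refine} and \eqref{eq:Pi}, for $i>\kappa(x)$,
\begin{equation}\label{eq:incr}
G_i(x)-G_{i-1}(x)=\sum_\alpha\phi_\alpha(x)\,\tau_\alpha
\Big(\int g\dd\nu_\alpha-\int g\dd\Pi'_\alpha\Big),
\end{equation}
where $\alpha$ runs through the inner active nodes of level $i$. By Lemma
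\ref{lem:cap}(a), these nodes lie at distance $\lesssim2^{-i}$ from $E$. So
$G_i(x)$ is eventually constant in $i$, and we define
\[
\Ext g:=G:=\lim_{i\to\infty}G_i .
\]
This map is linear and satisfies $G=g$ on $E$. It integrates $g$ against
probability measures on $E\cup\{\dagger\}$, whose restrictions to $E$ are the
$\pi_x$. The next proposition completes the proof of Theorem \ref{th:main}.

\begin{proposition}
$\|G\|^p_{L^p(\Omega)}\lesssim N_0(g)+N_1(g)$ and $[G]^p\lesssim N_1(g)+N_2(g)$.
\end{proposition}

\begin{proof}
Let $a_i=\sum_\alpha\tau_\alpha\Delta(\nu_\alpha,\Pi'_\alpha)\one_{B_\alpha}$,
summed over the inner active nodes of level $i$. By Lemma \ref{lem:pack},
\begin{equation}\label{eq:ai}
\int_{\R^d}\Big(\sum_{i\ge1}2^{is}a_i\Big)^p\lesssim N_1(g).
\end{equation}
By \eqref{eq:incr}, $|G-G_k|\le\sum_{i>k}a_i$ for all $k\in\Z$. Since
$|G_0(x)|^p\le2^d\int|g|^p\dd\Pi_x^0$, the first claim follows.

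For the second claim we show that, with $j,k$ as in \eqref{eq:jk},
\begin{equation}\label{eq:pointwise}
|G(x)-G(y)|\lesssim2^{k-j}\Delta(\Pi_x^k,\Pi_y^k)
+\sum_{i\ge1}(1\wedge2^{i-j})\big(a_i(x)+a_i(y)\big).
\end{equation}
If $k=j$, then $|G_k(x)-G_k(y)|^p\le4^d\Delta(\Pi_x^k,\Pi_y^k)^p$ by Jensen's
inequality, and the bound for $G-G_k$ gives \eqref{eq:pointwise}. If $k<j$, then
$k=\kappa(x)\vee\kappa(y)$, and $Q_k(x),Q_k(y)$ share a vertex $\alpha_0$. Thus
\[
G_k(x)-G_k(y)=\sum_\alpha(\phi_\alpha(x)-\phi_\alpha(y))
\Big(\int g\dd\Pi_\alpha-\int g\dd\Pi_{\alpha_0}\Big),
\]
summed over the vertices of the two cubes. Each difference of integrals is
$\lesssim\Delta(\Pi_x^k,\Pi_y^k)$ in absolute value. On level $i$ we have
$|\phi_\alpha(x)-\phi_\alpha(y)|\lesssim1\wedge2^{i-j}$, so this produces the
first term in \eqref{eq:pointwise}. For all $i>k$, formula \eqref{eq:incr} holds
at both $x$ and $y$. Subtracting and summing over $i$ produces the second term.

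The first term in \eqref{eq:pointwise} contributes $\lesssim N_2(g)$ to $[G]^p$.
The second contributes at most a multiple of
\[
\int_{\R^d}(1-s)\sum_{j\in\Z}2^{jsp}
\Big(\sum_{i\ge1}(1\wedge2^{i-j})a_i(x)\Big)^p\dd x .
\]
Note that $(1-s)\sum_{j}2^{jsp}(1\wedge2^{i-j})^p\lesssim2^{isp}$. By
Minkowski's inequality for the sum in $j$ and by \eqref{eq:ai}, the integral is
$\lesssim N_1(g)$.
\end{proof}

\begin{remark}
If $|\Omega|\le\frac12$, then no node of level $0$ is thin and the point
$\dagger$ never occurs. Then $\Ext1=1$, and Section \ref{sec:trace} gives
$N_1(g)+N_2(g)\lesssim[u]^p$. By scaling, every open set of finite measure
therefore has a kernel $J$ such that $\inf\{[u]^p:u\in\Vsp,\ u|_E=g\}$ is
comparable to $\iint|g(y)-g(z)|^pJ(y,z)\dd y\dd z$ for all traces $g$. The
constants are again independent of $\Omega$.
\end{remark}

\section{Nonlocal to Local}\label{sec:local}

To pass to the limit we use a standard estimate in the spirit of \cite{BBM}. If
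$v\in\Vsp$ vanishes a.e.\ on $\Omega^c$, then
\begin{equation}\label{eq:transl}
\theta(\xi):=\|v(\cdot+\xi)-v\|_{L^p(\R^d)}\le C(d,p)\,|\xi|^s\,[v]
\qquad(\xi\in\R^d).
\end{equation}
Indeed, $\theta$ is subadditive. So for every $m\ge0$
\[
\theta(\xi)^p\le C\fint_{|z|<2|\xi|}\theta(z)^p\dd z
\le C\,2^{mp}\fint_{|z|<2^{1-m}|\xi|}\theta(z)^p\dd z .
\]
Averaging in $m$ with the weights $(1-\gamma)\gamma^m$ bounds $\theta(\xi)^p$ by
$C|\xi|^{sp}(1-s)\int\theta(z)^p|z|^{-d-sp}\dd z$, which is at most
$2C|\xi|^{sp}[v]^p$.

\begin{proof}[Proof of Theorem \ref{th:local}]
We may assume $\Omega\neq\emptyset$. All constants depend only on $d$ and $p$.

\textbf{Step 1.} Let $\Omega_n=\{x\in\Omega:|x|<n,\ \dist(x,\Omega^c)>1/n\}$ for
large $n$. For $s\in[\frac12,1)$ let $\Ext_{n,s}$ be the operator of Theorem
\ref{th:main} for $\Omega_n$. For $u\in W^{1,p}(\R^d)$ put
\[
\mathcal P_{n,s}u=u-\Ext_{n,s}(u|_{\Omega_n^c}).
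\]
From $\|u(\cdot+z)-u\|_{L^p}\le2(1\wedge|z|)\|u\|_{W^{1,p}}$ and Theorem
\ref{th:main} we get
$\|\mathcal P_{n,s}u\|_{V^{s,p}(\Omega_n|\R^d)}\le C\|u\|_{W^{1,p}}$. Moreover,
$\mathcal P_{n,s}u$ vanishes outside $\Omega_n$, and it equals $u$ if
$u\in C_c^\infty(\Omega_n)$.

The space $W^{1,p}$ is separable and $L^p$ is reflexive. So there is a sequence
$s\to1$ along which $\mathcal P_{n,s}u$ converges weakly in $L^p(\R^d)$ for every
$u$. The limit $\mathcal P_nu$ is linear in $u$. By \eqref{eq:transl} and weak
lower semicontinuity,
\[
\|\mathcal P_nu(\cdot+\xi)-\mathcal P_nu\|_{L^p}\le C|\xi|\,\|u\|_{W^{1,p}} .
\]
Since $p>1$, this gives $\|\mathcal P_nu\|_{W^{1,p}}\le C\|u\|_{W^{1,p}}$. The
support of $\mathcal P_nu$ is compact in $\Omega$, so
$\mathcal P_nu\in W_0^{1,p}(\Omega)$.

\textbf{Step 2.} A subsequence of $(\mathcal P_n)$ converges in the weak operator
topology to an operator $\mathcal P:W^{1,p}(\R^d)\to W^{1,p}_0(\Omega)$ of norm at
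most $C$. It is the identity on $C_c^\infty(\Omega)$, so it is a projection onto
$W^{1,p}_0(\Omega)$. By Mikhlin's multiplier theorem, the map
\[
u\mapsto(1-\Delta)^{-1}\big(\one_\Omega u-\operatorname{div}(\one_\Omega\nabla u)\big),
\]
where $\Delta$ now is the Laplacian on $\R^d$, is bounded from $W^{1,p}(\Omega)$
to $W^{1,p}(\R^d)$ with norm at most $C$. It is the identity on
$C_c^\infty(\Omega)$. Composing it with $\mathcal P$ completes the proof of (i).

\textbf{Step 3.} Let $\Omega=K^c$. By the theorem of Havin and Bagby
\cite[Theorem 9.1.3]{AH}, a function $u\in W^{1,p}(\R^d)$ lies in
$W_0^{1,p}(K^c)$ if and only if its quasicontinuous representative vanishes
quasi-everywhere on $K$. Hence $u-\mathcal Pu$ depends only on $u|_K$ and has the
same trace as $u$. The map $u|_K\mapsto u-\mathcal Pu$ is the required right
inverse.
\end{proof}

\appendix

\section{Packing of active nodes}\label{app:pack}

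A family of cubes \emph{packs} if, for every cube $Q_0$, its members contained in
$Q_0$ have total volume $\lesssim|Q_0|$. For subfamilies of $\cD$ it suffices to
test $Q_0\in\cD$. A family packs if its members contain subsets of comparable
volume with bounded overlap. It also packs if there is a boundedly many-to-one
map into a packing family that sends each member to a cube of comparable size, at
a distance at most a multiple of that size.

\begin{proof}[Proof of Lemma \ref{lem:pack}]
\textbf{Step 1.} Let $\mathcal L$ consist of the light cubes that have level $0$
or are children of heavy cubes. The sets $Q\setminus Q^{\rm h}$,
$Q\in\mathcal L$, are pairwise disjoint. By \eqref{eq:heavy} their volume is at
least $(1-2^{-s})|Q|$. So $\mathcal L$ packs.

\textbf{Step 2.} Let $\eta^{p-1}=\frac12\,14^{-d}$, and let $\mathcal R$ consist
of the light cubes with $\lambda_R\ge\eta b_R$. For light $Q$, let
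$\mathcal G_j(Q)$ consist of the cubes $R\subset Q$ with $\ell_R=2^{-j}\ell_Q$
such that all cubes in $[R,Q]$ are light. Iterating \eqref{eq:a} with
$a=s(p-1)$ gives
\[
\sum_{R\in\mathcal G_j(Q)}|R|\,(2^{js}\lambda_R)^{p-1}
\le2^{-js/2}|Q|\lambda_Q^{p-1}.
\]
If $j\ge1$ and $R\in\mathcal G_j(Q)\cap\mathcal R$, then $\lambda_Q>0$ and
$\lambda_R\ge\eta b_R\ge\eta2^{-js}\lambda_Q$. Hence the cubes in
$\mathcal R\cap\bigcup_{j\ge0}\mathcal G_j(Q)$ have total volume $\lesssim|Q|$.
Every light dyadic subcube of $Q_0\in\cD$ belongs to some $\mathcal G_j(Q)$, where
either $Q=Q_0$, or $Q\in\mathcal L$ and $Q\subset Q_0$. By Step 1, $\mathcal R$
packs.

\textbf{Step 3.} We show that the cubes $B_\alpha$ of active nodes pack. This is
clear for level $0$. Let $\alpha$ have level $k\ge1$. Suppose $\cN_\alpha$
contains a light marked cube, or $B_\alpha$ contains a cube of $\cD_k$ with
$\lambda\ge\eta\eps$. That cube belongs to $\mathcal R$, so Step 2 takes care of
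all such nodes.

For the remaining nodes, $\cN_\alpha$ contains a heavy cube $P$, and
$\lambda<\eta\eps$ on all cubes of $\cD_k$ in $B_\alpha$. Let $Z_i$ be the union
of $7H$ over all heavy cubes $H$ of level at least $i$. These sets decrease in
$i$, and $B_\alpha\subset7P\subset Z_{k-1}$. If $H$ has level at least $k+3$ and
$7H$ meets $\frac12B_\alpha$, then $H\subset B_\alpha$. Passing to maximal heavy
cubes and using \eqref{eq:heavy}, we get
\[
|Z_{k+3}\cap\tfrac12B_\alpha|\le7^d\eta^{p-1}|B_\alpha|
=\tfrac12\,|\tfrac12B_\alpha| .
\]
So $B_\alpha\setminus Z_{k+3}$ has volume comparable to $|B_\alpha|$. These sets
have bounded overlap, because a point lies in $Z_{k-1}\setminus Z_{k+3}$ for at
most four values of $k$.

\textbf{Step 4.} By Step 3, $\cS$ packs. For $a>0$, the cubes $P\in\cS$ with
$\inf_P\psi>a$ therefore have total volume $\lesssim|\{\psi>a\}|$, as one sees by
passing to the maximal ones. Integration in $a$ gives the first inequality. For
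the second, note that $Q_\alpha:=v_\alpha+[0,\ell_\alpha)^d\in\cS$ for active
$\alpha$. For $\psi\ge0$ and $p'=p/(p-1)$, H\"older's inequality and the first
inequality give
\[
\int\psi\sum_\alpha x_\alpha\one_{B_\alpha}
\le2^d\sum_\alpha x_\alpha|Q_\alpha|\inf_{Q_\alpha}M\psi
\lesssim\Big(\sum_\alpha\ell_\alpha^dx_\alpha^p\Big)^{1/p}\|M\psi\|_{L^{p'}} .
\]
We conclude by the maximal theorem and duality.
\end{proof}

\section{Hardy inequalities for the dyadic tree}\label{app:hardy}

The equilibrium flow from a cube need not end in full cubes. We therefore use a
truncated flow and keep only the branches on which the truncation has little
effect.

\begin{proof}[Proof of Lemma \ref{lem:omega}]
\textbf{Step 1.} Fix $Q$ with $\lambda_Q>0$, and take $N$ so large that
$c^N:=w_Q(\lambda_Q^N)^{p-1}>0$. For dyadic $P\subset Q$ put
\[
U_P^N=\prod_{P\subsetneq P'\subset Q}(1-\lambda_{P'}^N),\qquad
a_P^N=\lambda_P^NU_P^N .
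\]
Define $U_P$ and $a_P$ in the same way from $\lambda$. If $P$ is not full,
\eqref{eq:rec} gives $w_P(a_P^N)^{p-1}=\sum_{R\prec P}w_R(a_R^N)^{p-1}$. Also,
$a^N$ vanishes on levels above $N$ and on proper subcubes of full cubes
$F\subset Q$. Hence $\omega^N(F):=w_F(a_F^N)^{p-1}/c^N$ is a finitely supported
probability vector on the maximal full subcubes $F$ of $Q$, and
\begin{equation}\label{eq:flow}
\omega^N\{F:F\subset P\}=w_P(a_P^N)^{p-1}/c^N\qquad(P\subset Q).
\end{equation}

If $\omega^N(F)>0$, then both $\sum_{P\in[F,Q]}a_P^N$ and $\sum_{P\in[F,Q]}a_P$
telescope to $1$. Integrating against $\omega^N$ gives
\[
\sum_Pw_P(a_P^N)^p=c^N=\sum_Pw_P(a_P^N)^{p-1}a_P .
\]
By H\"older's inequality, $\|a^N\|\le\|a\|$ in $\ell^p(w)$. We have $a^N\to a$
pointwise and $c^N\le c_Q$. So Fatou's lemma gives $\|a^N\|\to\|a\|<\infty$, and
hence $a^N\to a$ in $\ell^p(w)$. By \eqref{eq:flow},
\[
\sum_F\omega^N(F)\sum_{P\in[F,Q]}|a_P^N-a_P|\le(c^N)^{-1/p}\|a^N-a\|\to0 .
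\]
Call $F$ good if $\sum_{P\in[F,Q]}|a_P^N-a_P|\le\ell_Q$. Take the least $N$ such
that $c^N\ge c_Q/2$ and the good cubes have $\omega^N$-mass at least $\frac12$.
Let $\omega_Q$ be $\omega^N$ conditioned on the good cubes.

\textbf{Step 2.} Let $\omega_Q(F)>0$ and $\vartheta=(p-1)/2$. For $P\in[F,Q]$ we
have $a_P^N>0$ and
$U_P^N=1-\sum_{P\subsetneq P'\subset Q}a_{P'}^N\le U_P+\ell_Q$. Moreover
$\sum_{P\in[F,Q]}a_P^N(U_P^N)^{-1/2}\le\int_0^1t^{-1/2}\dd t=2$. H\"older's
inequality yields
\[
\Big(\sum_{P\in[F,Q]}\sigma_P\Big)^p
\le2^{p-1}\sum_{P\in[F,Q]}\sigma_P^p\,(a_P^N)^{1-p}(U_P+\ell_Q)^\vartheta .
\]
From $\omega_Q\le2\omega^N$, $c_Q\le2c^N$ and \eqref{eq:flow} we obtain
\[
w_Q\lambda_Q^p\sum_F\omega_Q(F)\Big(\sum_{P\in[F,Q]}\sigma_P\Big)^p
\le2^{p+1}\lambda_Q\sum_{P\subset Q}w_P\sigma_P^p\,(U_P+\ell_Q)^\vartheta .
\]
Now sum over $Q$. For fixed $P$, let $P=Q^0\subset Q^1\subset\cdots$ be the cubes
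of $\cD$ that contain $P$, and write $\lambda_i=\lambda_{Q^i}$. The coefficient
of $w_P\sigma_P^p$ is at most a multiple of
\[
1+\sum_{i\ge1}\lambda_ie^{-\vartheta(\lambda_1+\dots+\lambda_i)}
+\sum_{i\ge0}\ell_{Q^i}^\vartheta
\le1+\frac1\vartheta+\frac1{1-2^{-\vartheta}} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $y,\rho,S:\cD\to[0,\infty)$. Suppose that $y_Q^p\le S_Q$ on level $0$, and
that $y_R^p\le(1-t_Q)(y_Q+\rho_Q)^p+S_R$ whenever $R\prec Q$. Then
\[
\sum_{Q\in\cD}(w_Q\lambda_Q^p+m_Q)(y_Q+\rho_Q)^p
\lesssim\sum_{Q\in\cD}(w_Q\rho_Q^p+c_QS_Q).
\]
\end{lemma}

\begin{proof}
Put $\eta=\eps^p2^{-p}/5$ and
\[
\tilde c_Q=e^{Ab_Q}c_Q,\qquad\Phi_Q=\tilde c_Q-\eta m_Q,\qquad
\Psi_Q=\tilde c_Q-2^{sp}\eta m_Q .
\]
By \eqref{eq:heavy} and $A\eps\le\frac12$, we have
$c_Q/2\le\Psi_Q\le\Phi_Q\le2c_Q$. We claim that
\begin{equation}\label{eq:lyap}
(1-t_Q)\sum_{R\prec Q}\Phi_R\le e^{-2\lambda_Q}\Psi_Q .
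\end{equation}
For heavy $Q$ the left side vanishes. Let $Q$ be light and write
$\lambda=\lambda_Q\le\frac12$. Its children have the threshold
$b'=2^{-s}(b_Q\vee\lambda)$. By \eqref{eq:a} with $a=sp$,
\[
(1-t_Q)\sum_{R\prec Q}\tilde c_R
\le\tilde c_Q\exp\big(-t_Q+2p\lambda+A(b'-b_Q)\big).
\]
If $Q$ is not marked, then $A(b'-b_Q)=-A(1-2^{-s})b_Q\le-(2p+3)\lambda$. If $Q$
is marked, then $b'-b_Q\le\lambda$ and
$t_Q=\lambda/\eps\ge2A\lambda\ge(A+2p+3)\lambda$. In both cases the exponent is
at most $-3\lambda$. Further, $\sum_{R\prec Q}m_R=2^{sp}m_Q$, and
$t_Q2^{sp}\eta m_Q\le\lambda c_Q/5$ by \eqref{eq:heavy}. So the left side of
\eqref{eq:lyap} is at most
\[
(e^{-3\lambda}+\lambda/5)\,\tilde c_Q-2^{sp}\eta m_Q
\le e^{-2\lambda}\tilde c_Q-2^{sp}\eta m_Q\le e^{-2\lambda}\Psi_Q .
\]

By convexity, $(y+\rho)^p\le e^\lambda y^p+C\lambda^{1-p}\rho^p$ for
$0<\lambda\le1$. Together with \eqref{eq:lyap}, this gives
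\[
\sum_{R\prec Q}\Phi_Ry_R^p
\le e^{-\lambda_Q}\Psi_Qy_Q^p+Cw_Q\rho_Q^p+2\sum_{R\prec Q}c_RS_R .
\]
The inequality also holds for $\lambda_Q=0$, since its left side then vanishes.
Finally,
\[
\Phi_Q-e^{-\lambda_Q}\Psi_Q=(2^{sp}-1)\eta m_Q+(1-e^{-\lambda_Q})\Psi_Q
\gtrsim m_Q+w_Q\lambda_Q^p .
\]
Sum over the dyadic cubes of level less than $n$ inside a fixed $Q_0\in\cD_0$.
The terms $\Phi_Qy_Q^p$ telescope, and $\Phi_{Q_0}y_{Q_0}^p\le2c_{Q_0}S_{Q_0}$.
Letting $n\to\infty$ and summing over $Q_0$ proves the assertion with $y_Q$ in
place of $y_Q+\rho_Q$. Since $w_Q\lambda_Q^p+m_Q\le2w_Q$, the lemma follows.
\end{proof}

\end{document}
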